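# Scalar curvature integrals on noncollapsed three-manifolds without a pole

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a uniform $L^1$ curvature bound on noncollapsed three-manifolds with Ricci curvature bounded below. This is the noncollapsed Yau–Naber conjecture in dimension three. If $\mathrm{Ric}\ge0$ and the asymptotic volume ratio $V$ is positive, we show that Xu's formula $\lim r^{-1}\int_{B(p,r)}R=8\pi(1-V)$ holds without a pole, up to a nonnegative error $O((1-V)^2)$. Examples show that this order is optimal and that the limit need not exist.

## 1. Introduction

Manifolds are smooth, connected and without boundary, and $R$ is the scalar curvature. If $M^3$ is complete with $\mathrm{Ric}\ge0$, put $V=\lim_{r\to\infty}\mathrm{Vol}\,B(p,r)/(\frac43\pi r^3)$.

**Previous results.** Yau [Y, Problem 9] asked whether $r^{2-n}\int_{B(p,r)}R$ stays bounded when $\mathrm{Ric}\ge0$. For three-manifolds with a pole, Xu [X2] proved

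$$\lim_{r\to\infty}\frac1r\int_{B(p,r)}R=8\pi(1-V).\tag{1.1}$$

Hu [H1] and Xu [X4] proved (1.1) for nonnegative sectional curvature and $V>0$; finite-radius refinements are in [H2]. Under $\mathrm{Ric}\ge0$ there are Green-function-weighted analogues [X1, CXZ]. Unweighted bounds are known under two-sided positive scalar curvature bounds [MW], quadratic curvature decay [D], or local conformal flatness [M]. In general the answer to Yau's question is negative. Hao–Zhu [HZ] and Xu [X3] gave three-dimensional counterexamples, which have $V=0$.

The noncollapsed conjecture [N, Conjecture 2.18] asks for a bound on $\int_{B(p,1)}R$ in terms of lower bounds on Ricci curvature and volume. Such a bound is known under a lower sectional curvature bound (Petrunin [P]) and for Kähler manifolds (Jiang–Liu [JL]). In the general Riemannian case, including dimension three, the best estimate I know of is the $L^q$ Ricci bound for $q<1$ of Jiang–Naber (see [N, Theorem 2.17] and [CM]).

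**New results.**

**Theorem 1.** *If $(M^3,g)$ is complete, $\mathrm{Ric}\ge-2$ and $\mathrm{Vol}\,B(p,1)\ge v>0$, then*
$$\int_{B(p,1)}|\mathrm{Rm}|\,dV\le C(v).$$

By scaling, $\mathrm{Ric}\ge0$ and $V>0$ imply $\int_{B(p,r)}R\le C(V)r$ for all $p$ and $r$.

**Theorem 2.** *If $(M^3,g)$ is complete, $\mathrm{Ric}\ge0$ and $V\ge v>0$, then for every $p$,*
$$8\pi(1-V)\le\liminf_{r\to\infty}\frac1r\int_{B(p,r)}R\le\limsup_{r\to\infty}\frac1r\int_{B(p,r)}R\le8\pi(1-V)+C(v)(1-V)^2 .$$

**Theorem 3.** *Let $0<V<1$ and $Q<8\pi(1-V)+4\pi(1-V)^2/V$. There is a complete metric on $\mathbb R^3$ with $\mathrm{Ric}\ge0$ and asymptotic volume ratio $V$ for which the lower limit above equals $8\pi(1-V)$ and the upper limit is at least $Q$.*

Thus (1.1) itself fails without a pole, for every $V\in(0,1)$. We do not determine the best constant in Theorem 2.

**Method.** Under Ricci flow, the rate at which total scalar curvature is lost is controlled by the integral of $R$ times the least Ricci eigenvalue. We bound this eigenvalue *linearly* by the drop of the initial volume ratio at two separated points. These drops are summable over scales.

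The linear estimate is a Ricci flow counterpart of the sharp cone-splitting theorem of Cheeger–Jiang–Naber [CJN]. The summation on necks follows [JN, JL]. The use of subsolutions of $\partial_t-\Delta-R$ comes from [BCW], and the use of the Lichnerowicz heat equation to produce expanders from [DSS]. We also use standard Cheeger–Colding theory [C, CC1, CC2].

## 2. Ricci flow preliminaries

In Sections 2–6, constants $c,C$ depend only on $v$ unless indicated otherwise.

### Normalized flows

We use the following part of Simon–Topping [ST, Theorem 1.1]. Under the hypotheses of Theorem 1 there is a smooth Ricci flow on $B(p,0.99)\times[0,T_*]$, starting from $g$, with
$$\mathrm{Ric}\ge-\alpha,\qquad|\mathrm{Rm}|\le C/t,\qquad \mathrm{Vol}_{g(t)}B_{g(t)}(p,0.98)\ge c.$$
The last ball is relatively compact in the domain. Points of $B(p,1/4)$ are joined by minimizing $g(t)$-geodesics, and there $d_g-C\sqrt t\le d_{g(t)}\le e^{\alpha t}d_g$. The constants $T_*>0$ and $\alpha\ge2$ depend only on $v$.

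Rescale parabolically, multiplying lengths by any $\lambda\ge\lambda_0(v)$, and put $\kappa=\alpha/\lambda^2\le1$. We call the result a *normalized flow*. The symbols $d$, $d_x=d(x,\cdot)$, $B(x,r)$ and $B_r=B(p,r)$ refer to its initial metric.

For $\lambda_0$ large, $M\ne B_{1000}$, and $\mathrm{Vol}\,B(x,r)$ is comparable to $r^3$ for $x\in B_{1000}$, $r\le10$. By the estimates of Shi and Cheeger–Gromov–Taylor, on $B_{1000}\times(0,1]$ we have

$$\mathrm{Ric}\ge-\kappa,\quad |\nabla^k\mathrm{Rm}|\le C_kt^{-1-k/2},\quad \mathrm{inj}\ge c\sqrt t,\quad d-C\sqrt t\le d_{g(t)}\le e^{\kappa t}d.\tag{2.1}$$

In particular, interior parabolic estimates hold uniformly at scale $\sqrt t$. We only use times $t\le T_0$, where $T_0(v)\le10^{-6}$ is small.

Set
$$P=\mathrm{Ric}+2\kappa g,\qquad S=\operatorname{tr}P,\qquad a=\lambda_{\min}(P),\qquad \hat S=S-a,$$
$$dm_t=S\,dV_t,\qquad \mu=m_0 .$$
Then $a\ge\kappa$, $|\mathrm{Rm}|\le CS$, and $\frac23S\le\hat S\le S\le C/t$. Since $\partial_tdV_t=-R\,dV_t$, we have pointwise

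$$dV_t\le C\,dV_0,\qquad \int_0^{T_0}(S\,dV_t)\,dt\le C\,dV_0.\tag{2.2}$$

### Evolution inequalities

Write $\Box=\partial_t-\Delta$, using evolving orthonormal frames for tensors. Write $\mathrm{Rm}(h)_{ij}=R_{ikjl}h_{kl}$, with the convention $\mathrm{Rm}(g)=\mathrm{Ric}$. The Lichnerowicz heat equation $\Box h=2\mathrm{Rm}(h)$ is satisfied by $\mathrm{Ric}$, by $g+2t\,\mathrm{Ric}$, and by $\nabla^2u$ whenever $\Box u=0$.

**Lemma 4.** *The following hold in the sense of distributions.*

1. $(\Box-R)S\ge-4aS$.
2. $(\Box-R)\hat S\le C\hat S$.
3. *If $h$ is symmetric and $\Box h=2\mathrm{Rm}(h)$, then $(\Box-R)|h|\le C|h|$.*
4. *If $\Box u=0$, $h=\nabla^2u$ and $\psi=P(\nabla u,\nabla u)$, then*
$$(\Box-R)\psi\le\operatorname{div}W+C(|\nabla h|^2+S|h|^2+\psi),\qquad |W|\le C|h||\nabla h|.$$

*Proof.* Let $\lambda_1\le\lambda_2\le\lambda_3$ be the Ricci eigenvalues. In an eigenframe, with $\{i,j,k\}=\{1,2,3\}$, the sectional curvatures are $K_{ij}=(\lambda_i+\lambda_j-\lambda_k)/2$, and
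$$2\mathrm{Rm}(\mathrm{Ric})_{ii}=\lambda_i(\lambda_j+\lambda_k)+(\lambda_j-\lambda_k)^2=R\lambda_i-4K_{ij}K_{ik}.\tag{2.3}$$

(1) We have $(\Box-R)S=2|P|^2-S^2-2\kappa S+24\kappa^2$, and
$$S^2-2|P|^2=2a\hat S-a^2-(\lambda_2-\lambda_3)^2\le2aS.$$
Now use $\kappa\le a$.

(2) The function $\lambda_1$ is locally semiconcave and satisfies $\Box\lambda_1\ge2\mathrm{Rm}(\mathrm{Ric})_{11}$ in the barrier sense, hence distributionally. Therefore
$$(\Box-R)\hat S\le-2\lambda_1(\lambda_2+\lambda_3-\lambda_1)-4\kappa R\le2\kappa\hat S+12\kappa^2\le C\hat S.$$

(3) The expression $R|h|^2-2\langle\mathrm{Rm}(h),h\rangle$ is linear in $\mathrm{Ric}$. For $\mathrm{Ric}=e_3\otimes e_3$ it equals
$$(h_{11}+h_{22}-h_{33})^2+4h_{13}^2+4h_{23}^2.$$
So it is nonnegative if $\mathrm{Ric}\ge0$, and at least $-C\kappa|h|^2$ if $\mathrm{Ric}\ge-\kappa$. Apply Kato's inequality.

(4) Put $X=\nabla u$ and $Y=\mathrm{Ric}(X)$. Then $\Box X=0$. The Ricci identity gives $|Y|+|\mathrm{Rm}(\cdot,\cdot)X|\le C|\nabla h|$. Using $X_j\nabla_kR_{ij}=\nabla_kY_i-R_{ij}h_{jk}$, we compute
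$$\Box\,\mathrm{Ric}(X,X)=2\mathrm{Rm}(\mathrm{Ric})(X,X)-4h_{ki}\nabla_kY_i+2R_{ij}h_{ik}h_{jk}.$$
By (2.3), the first term on the right differs from $R\,\mathrm{Ric}(X,X)$ by at most $C|\mathrm{Rm}(\cdot,\cdot)X|^2$. The second term is $\operatorname{div}(-4hY)+O(|\nabla h|^2)$. Finally, $(\Box-R)(2\kappa|X|^2)\le6\kappa^2|X|^2\le6\psi$. ∎

### Localization

For $x\in B_{50}$ there is a continuous function $\varrho_x$ on $B_{100}\times[0,T_0]$, smooth for $t>0$, with

$$|\varrho_x-d_x|\le C\sqrt t,\qquad|\nabla\varrho_x|\le C,\qquad|\partial_t\varrho_x|+|\nabla^2\varrho_x|\le C/\sqrt t.\tag{2.4}$$

To construct it, take at time $t_j=2^{-j}$ a partition of unity $\chi_i$ subordinate to $g(t_j)$-balls of radius $c\sqrt{t_j}$ with centers $x_i$. By (2.1), the function $\sum_i d(x,x_i)\chi_i$ satisfies (2.4) for $t\in[t_j/2,2t_j]$. Patch these functions with a partition of unity in $\log t$.

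We repeatedly use the identity
$$\frac{d}{dt}\int f\phi\,dV_t=\int\big(\phi(\Box-R)f+f(\partial_t+\Delta)\phi\big)dV_t$$
for compactly supported $\phi$. We need two kinds of test functions.

*Exponential weights.* Let $\xi$ be a smooth cutoff of $\varrho_x$, equal to $1$ where $\varrho_x\le1$ and to $0$ where $\varrho_x\ge3/2$. Put $\omega=\omega_{x,r}=e^{-\varrho_x/r}\xi^{100}$. It is supported in $B(x,2)$. Since $\xi^{98}\le t^{-1/4}\xi^{100}+t^{49/4}$, for $0<t\le r^2\le T_0$ we get

$$|\partial_t\omega|+|\Delta\omega|+\frac{|\nabla\omega|^2}{\omega}\le\beta(t)\,\omega+Ct^{10},\qquad\beta(t)=\frac C{r\sqrt t}+\frac C{t^{3/4}}.\tag{2.5}$$

Note that $\int_0^{r^2}\beta\le C$.

**Lemma 5.** *Let $x\in B_{50}$. Suppose $f$ is locally Lipschitz on $B(x,2)\times[0,T_0]$, with $0\le f\le C/t$ and $(\Box-R)f\le Cf$. Then*
$$f(x,t)\le Ct^{-3/2}\int_{B(x,2)}e^{-d_x/\sqrt t}f(\cdot,0)\,dV_0+Ct^8.$$

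*Proof.* For $\omega=\omega_{x,\sqrt t}$, the function $I(s)=\int f\omega\,dV_s$ satisfies $I'\le(\beta+C)I+Cs^9$. Hence $I(s)\le CI(0)+Ct^{10}$ for $s\le t$. Apply the parabolic mean value inequality at scale $c\sqrt t$. ∎

*Expanding cutoffs.* Given $\sigma\in(0,\frac12]$, choose a smooth nonincreasing $\eta$ with $\eta=1$ on $(-\infty,1]$, $\eta=0$ on $[1+\sigma,\infty)$, and $\eta''\ge-C_\sigma\eta$. For $r\le1$ put $\phi=\eta((\varrho_x-A\sqrt t)/r)$, with $A=A(v)$ large.

By (2.4), $(\partial_t+\Delta)\phi\ge-C_\sigma r^{-2}\phi$. For $t\le c_\sigma r^2$, the function $\phi$ equals $1$ on $B(x,r)$ and is supported in $B(x,(1+2\sigma)r)$. Lemma 4(1) gives
$$\frac d{dt}\int\phi\,dm_t\ge-\int(C_\sigma r^{-2}+4a)\phi\,dm_t.$$
Since $a\le C/t$, there is $\gamma=\gamma(v)$ such that

$$m_s(B(x,r))\le(t/s)^\gamma\, m_t(B(x,2r))\qquad(0<s\le t\le cr^2).\tag{2.6}$$

Taking instead $x=p$ and $r=1$, we get for $T\le c_\sigma$

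$$\mu(B_1)\le e^{C_\sigma T}\big(m_T(B_{1+2\sigma})+4\mathcal L(T)\big),\qquad\mathcal L(T):=\int_0^T\!\!\int_{B_2}a\,dm_t\,dt.\tag{2.7}$$

Our main task is to estimate $\mathcal L$.

## 3. Approximate cone functions

This section concerns the initial metric. Let $V_{-1}(s)$ be the volume of a ball of radius $s$ in $\mathbb H^3$. Define
$$\theta_y(s)=1-\frac{\mathrm{Vol}\,B(y,s)}{V_{-1}(s)},\qquad E(y,\rho)=\rho+\int_\rho^1\frac\rho s\,d\theta_y(s).$$
By Bishop–Gromov, $\theta_y$ is nondecreasing, with $\theta_y(0+)=0$ and $\theta_y\le1$. For $s,r\le1$, volume comparison and Fubini's theorem give

$$|\theta_x(s)-\theta_y(s)|\le C\frac{d(x,y)}s,\qquad\int_0^rE(y,\rho)\frac{d\rho}\rho=r+\int_0^1\min\Big(1,\frac rs\Big)d\theta_y(s)\le2.\tag{3.1}$$

**Lemma 6.** *Let $y\in B_{10}$, $\rho^2\le T_0$ and $E=E(y,\rho)$. There is $F\in C_c^\infty(B(y,1))$ with $|F|\le C$ and*

$$|F-\tfrac12d_y^2|\le CE^{1/4}\rho^2(1+d_y/\rho)^3,\tag{3.2}$$

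$$\int_{B_{100}}\big(|\nabla^2F-g|^2+P(\nabla F,\nabla F)\big)e^{-d_y/\rho}\,dV_0\le CE\rho^3.\tag{3.3}$$

*Proof.* Let $r_j=2^j\rho$ for $0\le j\le J$, where $\frac1{32}<r_J\le\frac1{16}$. Put $e_j=\min(1,2^jE)$. Then $e_j\ge r_j$ and $\theta_y(16r_j)-\theta_y(8r_j)\le Ce_j$.

*One scale.* Fix $r=r_j$ and $U=B(y,8r)$. By Laplacian comparison, the signed measure $\Pi=3-\Delta(d_y^2/2)$ is at least $-Cr^2\,dV_0$ on $B(y,16r)$. With $\mathcal V(s)=\mathrm{Vol}\,B(y,s)$,
$$\int\min\{1,(2-d_y/8r)_+\}\,d\Pi=\frac1{8r}\int_{8r}^{16r}(3\mathcal V-s\mathcal V')\,ds\le Cr^3e_j,$$
because $3\mathcal V-s\mathcal V'\le sV_{-1}\theta_y'$. Hence $|\Pi|(U)\le Cr^3e_j$.

By the local Sobolev inequality and Moser iteration, the $H_0^1(U)$ solution of $\Delta\varphi=b+\operatorname{div}Z$ satisfies

$$\|\varphi\|_\infty\le C(r^2\|b\|_\infty+r\|Z\|_\infty).\tag{3.4}$$

Let $w\in H^1_0(U)$ solve $\Delta w=\Pi=3-\operatorname{div}(d_y\nabla d_y)$. Then $|w|\le Cr^2$ by (3.4). Test the equation against $w$, and against the functions $\varphi$ in (3.4) for arbitrary bounded $b,Z$. This gives

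$$\int_U\big(|w|+r|\nabla w|+|\nabla w|^2\big)\le Cr^2|\Pi|(U)\le Cr^5e_j.\tag{3.5}$$

The function $F_j=d_y^2/2+w$ solves $\Delta F_j=3$, so it is smooth in $U$. The gradient estimate gives $|\nabla F_j|\le Cr$ on $B(y,7r)$. Together with (3.5) and noncollapsing, this yields $|w|\le Cr^2e_j^{1/4}$ on $B(y,6r)$.

Bochner's formula reads
$$\Delta\big(\tfrac12|\nabla F_j|^2-F_j\big)=|\nabla^2F_j-g|^2+\mathrm{Ric}(\nabla F_j,\nabla F_j).$$
The function in parentheses equals $d_y\langle\nabla d_y,\nabla w\rangle+\frac12|\nabla w|^2-w$ almost everywhere. So its $L^1$ norm is at most $Cr^5e_j$. Integrating against a Cheeger–Colding cutoff, we get

$$\int_{B(y,6r)}\big(|\nabla^2F_j-g|^2+P(\nabla F_j,\nabla F_j)\big)\le Cr^3e_j.\tag{3.6}$$

*Gluing.* Take Cheeger–Colding cutoffs $\chi_j$ equal to $1$ on $B(y,r_j)$ and supported in $B(y,2r_j)$, with $r_j|\nabla\chi_j|+r_j^2|\Delta\chi_j|\le C$. Set
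$$F_{J+1}=0,\qquad G_j=\chi_j(F_j-F_{j+1}),\qquad F=\sum_{j=0}^JG_j.$$
For $j<J$ the difference $F_j-F_{j+1}$ is harmonic on $B(y,8r_j)$, with $L^1$ norm at most $Cr_j^5e_j$. The mean value and gradient estimates give
$$|G_j|+r_j|\nabla G_j|+r_j^2|\Delta G_j|\le Cr_j^2e_j.$$
This also holds for $j=J$, since $e_J\ge\frac1{32}$. The integrated Bochner formula now gives $\int(|\nabla^2G_j|^2+P(\nabla G_j,\nabla G_j))\le Cr_j^3e_j$.

We have $F=F_0$ on $B(y,\rho)$, and $F=F_{j+1}+G_j$ on $B(y,r_{j+1})\setminus B(y,r_j)$. So (3.2) holds on $B(y,r_J)$. By (3.6), this ball contributes at most $C\sum_j r_j^3\,2^jE\,e^{-2^j}\le CE\rho^3$ to (3.3). Outside it, $F=G_J$, and both estimates follow from $d_y\ge\frac1{32}$ and $E\ge\rho$. ∎

## 4. A linear estimate for the least Ricci eigenvalue

For $x\in B_5$ and $y,z\in B_{10}$ put $\ell=1+(d(x,y)+d(x,z))/\rho$. For a constant $\Lambda$, define
$$D(x,\rho)=\inf\big\{e^{\Lambda\ell}\big(E(y,\rho)+E(z,\rho)\big):\ y,z\in B_{10},\ d(y,z)\ge\rho\big\}.$$
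Then

$$D\le C(\Lambda),\qquad D(x',\rho)\le e^{2\Lambda d(x,x')/\rho}D(x,\rho).\tag{4.1}$$

**Proposition 7.** *There is $\Lambda=\Lambda(v)$ such that, for $x\in B_5$, $\rho^2\le T_0$, $\tau\in(0,1]$ and $t=\tau\rho^2$,*
$$\int_{B(x,\rho)}a\,dV_t\le C(v,\tau)\,\rho\,D(x,\rho).$$

*Proof.* Fix admissible $y,z$, and put $\delta=e^\ell(E(y,\rho)+E(z,\rho))\ge\rho$. Let $F_y,F_z$ be given by Lemma 6. Solve $\Box u=0$ with $u(\cdot,0)=F_y-F_z$ and zero boundary values on a smooth domain between $B_{200}$ and $B_{300}$.

Put $h=\nabla^2u$ and $\psi=P(\nabla u,\nabla u)$. Since $|u|\le C$, interior estimates give $|h|\le C/s$ and $\psi\le C/s^2$ on $B_{100}$ at time $s$. By (3.3),

$$\int_{B_{100}}(|h|^2+\psi)e^{-d_x/\rho}\,dV_0\le C\delta\rho^3.\tag{4.2}$$

*Step 1: pointwise bounds for $h$.* Let $H=e^{-d_x/2\rho}|h(\cdot,0)|$, so that $\|H\|_2^2\le C\delta\rho^3$. Let $\mathcal MH$ be its Hardy–Littlewood maximal function for the initial metric, over radii at most $2$. For $q\in B_{50}$ and $s\le\rho^2$, Lemmas 4(3) and 5 give

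$$\begin{aligned}e^{-d_x(q)/2\rho}|h|(q,s)&\le Cs^{-3/2}\int_{B(q,2)}e^{-d_q/2\sqrt s}H\,dV_0+Cs^8\\&\le C\min\{\mathcal MH(q),\,s^{-3/4}\|H\|_2\}+Cs^8.\end{aligned}\tag{4.3}$$

*Step 2: integral bounds.* Let $\omega=\omega_{x,\rho}$. The bound $\mathcal MH$ does not depend on time. Hence (2.2) and the $L^2$ maximal inequality give
$$\int_0^{\rho^2}\!\!\int S|h|^2\omega\,dV_s\,ds\le C\int_{B(x,2)}(\mathcal MH+\rho^{16})^2dV_0\le C\delta\rho^3.$$
Next, $(\Box-R)|h|^2\le-2|\nabla h|^2+CS|h|^2$. By (2.5), (4.2) and Gronwall's inequality,
$$\sup_{s\le\rho^2}\int|h|^2\omega\,dV_s+\int_0^{\rho^2}\!\!\int|\nabla h|^2\omega\,dV_s\,ds\le C\delta\rho^3.$$
Now integrate Lemma 4(4) against $\omega$. The divergence term contributes at most $C\int(|\nabla h|^2\omega+|h|^2|\nabla\omega|^2/\omega)$. By (2.5) and the last display, its time integral is at most $C\delta\rho^3$. Gronwall's inequality yields

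$$\int_{B(x,\rho)}a|\nabla u|^2\,dV_t\le C\int\psi\,\omega\,dV_t\le C\delta\rho^3.\tag{4.4}$$

*Step 3: a lower bound for $|\nabla u|$.* Consider minimizing $g(t)$-geodesics from $y$ to $z$, and from $y$ to the points of $B(x,\rho)$. They have length at most $2\ell\rho$ and lie in $B_{50}\cap B(x,C\ell\rho)$. On this set, (4.3) gives

$$|h|(\cdot,s)\le e^{C\ell}\delta^{1/2}\rho^{3/2}s^{-3/4}.\tag{4.5}$$

This bound is integrable in $s$, and $\partial_su=\operatorname{tr}h$. If $\delta\le1$, then (3.2) and (4.5) imply
$$u(z,t)-u(y,t)\ge d(y,z)^2-e^{C\ell}\delta^{1/4}\rho^2.$$

Choose $C_1=C_1(v)$ large, and suppose first that $e^{C_1\ell}\delta^{1/4}\le\tau$. Then $u(z,t)-u(y,t)\ge\rho^2/2$. So $|\nabla u|\ge\rho/(4\ell)$ somewhere on the geodesic from $y$ to $z$. Integrating (4.5) along the geodesics gives $|\nabla u|\ge\rho/(8\ell)$ on $B(x,\rho)$ at time $t$. By (4.4), $\int_{B(x,\rho)}a\,dV_t\le C\ell^2\delta\rho$.

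Otherwise $e^{4C_1\ell}\delta\ge\tau^4$, and we use the trivial bound $\int_{B(x,\rho)}a\,dV_t\le C\rho/\tau$. In both cases the integral is at most $C(v,\tau)\rho\,e^{4C_1\ell}\delta$. Take $\Lambda=4C_1+1$. ∎

## 5. Proof of Theorem 1

We will choose the points $y,z$ by averaging against a measure that does not depend on the scale. At almost Euclidean scales this measure is $\mu$ itself. At the other scales it is the packing measure of a neck.

### Almost Euclidean scales

**Lemma 8.** *There are $C,\tau_0$ depending only on $v$ with the following property. For each $\tau\le\tau_0$ there is $\varepsilon_0(v,\tau)>0$ such that, if $\varepsilon\le\varepsilon_0$, $\rho\le\varepsilon^2$, $x\in B_5$ and $\theta_x(\rho/\varepsilon^2)\le\varepsilon$, then for $t=\tau\rho^2$ and $r\in\{4\rho,20\rho\}$,*
$$m_t(B(x,r))\le C\mu\big(B(x,4r)\setminus B(x,r)\big)+C\tau\,m_t(B(x,8r)).$$

*Proof.* Fix $\tau$. We first show that, along any sequence of such data with $\varepsilon\to0$, the metrics $\rho^{-2}g(t)$ based at $x$ converge smoothly to $\mathbb R^3$.

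The metrics $\rho^{-2}g(0)$ converge to $\mathbb R^3$ in the Gromov–Hausdorff sense, by almost maximal volume. By (2.1), the metrics $\rho^{-2}g(t)$ subconverge smoothly to a complete manifold with $\mathrm{Ric}\ge0$ at finite Gromov–Hausdorff distance from $\mathbb R^3$. Its blow-down is $\mathbb R^3$. By Colding's volume convergence theorem its asymptotic volume ratio is $1$, so it is Euclidean.

Thus, for small $\varepsilon_0$, the function $b=d_{g(t)}(x,\cdot)$ has $\nabla^2(b^2/2)$ as close to $g(t)$ as we wish on $\{b\le3r\}$. The tensor $\frac R2g-\mathrm{Ric}$ is divergence free, has trace $R/2$, and has norm at most $CS$. Integrate it against the covariant derivative of $\chi(b/r)\nabla(b^2/2)$, where $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. With $\mathcal A=\{2r\le b\le3r\}$, we get
$$\tfrac12\int\chi R\,dV_t\le\tfrac14\int\chi S\,dV_t+Cm_t(\mathcal A).$$
Since $R=S-6\kappa$ and $m_t(\mathcal A)\ge c\kappa r^3$, it follows that $m_t(B(x,r))\le Cm_t(\mathcal A)$.

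Let $\zeta=\eta(\varrho_x/r)$, where now $\eta$ is a cutoff equal to $1$ on $[1.9,3.1]$ and supported in $(1.1,3.9)$. For small $\tau_0$, we have $\zeta=1$ on $\mathcal A$ at time $t$, and $\zeta$ is supported in $B(x,4r)\setminus B(x,r)$ at all times $s\le t$.

Fix an integer $k\ge\max(4,8\gamma)$. Put $I(s)=\int\hat S\zeta^k\,dV_s$ and $Y=m_t(B(x,8r))$. Lemma 4(2), Hölder's inequality and (2.6) give
$$I'\le\frac C{r\sqrt s}\int\hat S\zeta^{k-2}dV_s\le\frac C{r\sqrt s}\Big(\frac ts\Big)^{1/4}Y^{2/k}I^{1-2/k}.$$
So $I(t)^{2/k}\le I(0)^{2/k}+C\sqrt\tau\,Y^{2/k}$. Therefore $I(t)\le CI(0)+C\tau Y$, which proves the lemma. ∎

For $\rho\le\varepsilon^2$ let $Z_\rho=\{q\in B_4:\theta_q(\rho/\varepsilon^2)>\varepsilon/2\}$.

**Proposition 9.** *There are $\tau,\varepsilon_0,C$ depending only on $v$ such that, for $\varepsilon\le\varepsilon_0$ and $T\le\tau\varepsilon^4$,*
$$\mathcal L(T)\le C\varepsilon\,\mu(B_4)+C\sqrt T+C\int_0^{\sqrt{T/\tau}}\!\!\int_{Z_\rho}D(q,\rho)\,dV_0(q)\,\frac{d\rho}{\rho^3}.$$

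*Proof.* Let $\rho\le\varepsilon^2$ and $t=\tau\rho^2$. Take a maximal $\rho$-separated set $\{x_i\}\subset B_4$, and put
$$w_i=e^{-d(x_i,B_2)/\rho},\quad D_i=D(x_i,\rho),\quad M_i=m_t(B(x_i,4\rho)),\quad\Sigma=\sum_iw_iD_iM_i.$$
We have $M_i\le C\rho/\tau$. The mean value inequality for $\hat S$ and (2.6) give $S(\cdot,t)\le Ct^{-3/2}M_i$ on $B(x_i,\rho)$. By Proposition 7,

$$t\int_{B_2}a\,dm_t\le C(v,\tau)\Sigma.\tag{5.1}$$

We split $\Sigma$ into three parts.

(i) The indices with $x_i\notin B_3$ have $w_i\le e^{-1/\rho}$. They contribute at most $C\rho/\tau$.

(ii) Suppose $x_i\in B_3$ and $\theta_{x_i}(\rho/\varepsilon^2)>\varepsilon$. Then $B(x_i,\rho)\subset Z_\rho$ by (3.1), if $\varepsilon_0$ is small. By (4.1), these indices contribute at most $C\tau^{-1}\rho^{-2}\int_{Z_\rho}D\,dV_0$.

(iii) For each remaining index, Lemma 8 gives two annuli $A_1,A_2\subset B(x_i,80\rho)$, at distance at least $4\rho$ from each other, with
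$$M_i\le C\min\{\mu(A_1),\mu(A_2)\}+C\tau\sum_{j:\,d(x_i,x_j)\le161\rho}M_j.$$
By definition, $D_i\le C(\inf_{A_1}E+\inf_{A_2}E)$. Also $w_iD_i\le Cw_jD_j$ for each $j$ in the last sum. By (3.1), the annuli lie in
$$G_\rho=\{y\in B_4:\theta_y(\rho/\varepsilon^2)\le2\varepsilon\}.$$
By bounded overlap, these indices contribute at most $C\int_{G_\rho}E\,d\mu+C\tau\Sigma$, with $C$ independent of $\tau$.

Fix $\tau\le\tau_0$ with $C\tau\le\frac12$, and then fix $\varepsilon_0$. Absorbing $C\tau\Sigma$ and using (5.1), we obtain
$$t\int_{B_2}a\,dm_t\le C\int_{G_\rho}E(y,\rho)\,d\mu(y)+C\rho+C\rho^{-2}\int_{Z_\rho}D\,dV_0.$$
Integrate against $dt/t=2\,d\rho/\rho$. For $y\in B_4$ let $\rho_y=\sup\{\rho\le\varepsilon^2:y\in G_\rho\}$. Splitting the last integral in (3.1) at $s=\rho_y/\varepsilon^2$ gives
$$\int_0^{\rho_y}E(y,\rho)\frac{d\rho}\rho\le\varepsilon^2+2\varepsilon+\varepsilon^2\le4\varepsilon.$$
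The proposition follows. ∎

### The remaining scales

A ball of radius $s$ is *$(k,\eta)$-symmetric* if it is $\eta s$-close, in the Gromov–Hausdorff sense, to the ball about a vertex of a cone $\mathbb R^k\times C(Z)$. We use the following part of the neck structure and neck decomposition theorems [CJN, Definition 2.4, Theorems 2.9 and 2.12], with $n=3$ and $k=1$. The smooth case is also recorded in [JL, §2.2].

*Let $\eta>0$ and $\delta\le\delta(v,\eta)$. A noncollapsed unit ball in a complete three-manifold with $\mathrm{Ric}\ge-2$ is covered by countably many balls $B(x_b,r_b)$ and sets*
$$U_a=B(x_a,r_a)\setminus\bigcup_{y\in\mathcal C_a}\overline B(y,r_y),$$
*where $r_a,r_b\le1$ and $\sum r_a+\sum r_b\le C(v,\eta,\delta)$. Each $B(x_b,2r_b)$ is $(2,2\eta)$-symmetric. Each $\mathcal C_a\subset B(x_a,2r_a)$ is a closed set that contains $x_a$ and carries a measure $\nu_a$. For $y\in\mathcal C_a$:*

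- *$B(y,s)$ is $(1,\delta^2)$-symmetric whenever $r_y\le s\le r_a/\delta$.*
- *If $s\ge r_y$ and $B(y,2s)\subset B(x_a,2r_a)$, then the image of the model axis in $B(y,s)$ lies within $s/1000$ of $\mathcal C_a$, and $A^{-1}s\le\nu_a(B(y,s))\le As$, with $A$ universal.*

**Proposition 10.** $\displaystyle\int_0^{\varepsilon^2}\!\!\int_{Z_\rho}D\,dV_0\,\frac{d\rho}{\rho^3}\le C(v,\varepsilon)$.

*Proof.* In this proof, constants may depend on $\varepsilon$. Cover $B_4$ by boundedly many unit balls and decompose each one. Put $\mathfrak r(q)=\sup\{s\le1:\theta_q(s)\le\varepsilon/2\}$. Then $\mathfrak r\le\rho/\varepsilon^2$ on $Z_\rho$.

If $\eta$ and then $\delta$ are small in terms of $v$ and $\varepsilon$, we claim that

$$\mathfrak r\ge cr_b\ \text{ on }B(x_b,r_b),\qquad\mathfrak r\ge c\,d(\cdot,\mathcal C_a)\ \text{ on }U_a.\tag{5.2}$$

By [CC2], a noncollapsed three-dimensional limit cone that splits off $\mathbb R^2$ is $\mathbb R^3$. One that splits off $\mathbb R$ is $\mathbb R\times C(S^1)$, with cone angle at least $c(v)$, and is flat off its axis.

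Let $q\in U_a$ and $s=d(q,\mathcal C_a)$. If $s\le r_a/10$, consider $B(y,2s)$, where $y\in\mathcal C_a$ is nearest to $q$; note that $r_y\le s$. Otherwise consider $B(x_a,r_a)$. In either case the ball and its double are $(1,\delta^2)$-symmetric, and the distance from $q$ to the axis is at least $1/20$ of the radius. Compactness and volume convergence now give (5.2).

Since $D\le C$, a subset of a ball of radius $r$ contributes at most $Cr$ to the integral over the scales $\rho\ge c'r$, for any fixed $c'>0$. By (5.2), this handles the balls $B(x_b,r_b)$ completely. It remains to treat $U_a$ at scales $\rho\le c'r_a$, with $c'$ small.

Let $q\in Z_\rho\cap U_a$, and let $y\in\mathcal C_a$ be nearest to $q$. By (5.2), $r_y\le d(q,y)\le K\rho$, where $K=K(v,\varepsilon)\ge1$. The sets
$$B(y,K\rho)\quad\text{and}\quad B(y,4A^2K\rho)\setminus B(y,2K\rho)$$
are at distance at least $\rho$ from each other. Each has $\nu_a$-measure at least $K\rho/A$. Hence
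$$D(q,\rho)\le\frac C\rho\int_{B(q,5A^2K\rho)}E(z,\rho)\,d\nu_a(z).$$
Let $W$ be the union of these balls $B(q,5A^2K\rho)$ over all such $q$ and $\rho$. It is covered by boundedly many balls $B(y,r_a/4)$ with $y$ as above, so $\nu_a(W)\le Cr_a$. By Fubini's theorem and (3.1),
$$\int_0^{c'r_a}\!\!\int_{Z_\rho\cap U_a}D\,dV_0\,\frac{d\rho}{\rho^3}\le C\int_W\int_0^1E(z,\rho)\frac{d\rho}\rho\,d\nu_a(z)\le Cr_a.$$
Sum over the decomposition. ∎

### Absorption

Take $T=\tau\varepsilon^4$ and $\sigma=\frac12$ in (2.7). Since $m_T(B_2)\le C/T$, Propositions 9 and 10 show that every normalized flow satisfies

$$\mu(B_1)\le C\varepsilon\,\mu(B_4)+C(v,\varepsilon).\tag{5.3}$$

Return to the original metric of Theorem 1. Unit balls centered in $B(p,2)$ are uniformly noncollapsed, so (5.3) applies at each such center, with $\lambda=1/r$. For the measure $\nu=(R+6\alpha)\,dV$ and $r\le r_0(v)$, it reads
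$$\nu(B(x,r))\le C\varepsilon\,\nu(B(x,4r))+C(v,\varepsilon)r.$$
Let $\Theta$ be the supremum of $\nu(B(x,r))/r$ over all $r\le r_0$ and $x$ with $d(p,x)+8r\le2$. It is finite because the metric is smooth.

For such a pair, $B(x,4r)$ is covered by boundedly many balls of radius $r/2$ centered in it. Each of these is admissible in the supremum. Thus $\Theta\le C\varepsilon\Theta+C(v,\varepsilon)$. Choosing $\varepsilon$ small gives $\Theta\le C(v)$. Since $|\mathrm{Rm}|\,dV\le C\,d\nu$, a covering of $B(p,1)$ proves Theorem 1. ∎

## 6. Proof of Theorem 2

**Lemma 11.** *Let $(N^3,g,o)$ be complete, with $\mathrm{Ric}\ge0$, $R\le C$ and asymptotic volume ratio $V\ge v$. Suppose $\nabla^2F=g+2\,\mathrm{Ric}$ and $|\nabla F|(o)\le C$. Then for all $r>0$,*
$$\Big|\int_{B(o,r)}R-8\pi(1-V)r\Big|\le C,\qquad\int_N\lambda_{\min}(\mathrm{Ric})\le C.$$

*Proof.* Taking the divergence of the equation gives $\mathrm{Ric}(\nabla F)=-\nabla R$. After adding a constant to $F$, we therefore have $|\nabla F|^2+4R=2F$. Put $f=\sqrt{2F}$. Then $|\nabla f|^2=1-4R/f^2$. Together with $\nabla^2F\ge g$, this gives $|f-d_o|\le C$.

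For $s\ge s_0(v)$, the level sets $\{f=s\}$ are spheres, since $F$ is proper and strictly convex. By Theorem 1, $I(s):=\int_{\{f\le s\}}R\le Cs$. Hence $\int_{\{f\ge s_0\}}R/f^2\le C$.

Let $n=\nabla f/|\nabla f|$, and let $\chi$ be a cutoff equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Then
$$\int_{\{s\le f\le2s\}}\mathrm{Ric}(n,n)\le\frac C{s^2}\int\chi(f/s)\,\mathrm{Ric}(\nabla F,\nabla F)=\frac C{s^2}\int R\operatorname{div}\big(\chi(f/s)\nabla F\big)\le\frac Cs.$$
Summing dyadically gives $\int_{\{f\ge s_0\}}\mathrm{Ric}(n,n)\le C$. This proves the second claim.

Let $\mathcal V(s)=\mathrm{Vol}\{f\le s\}$. Integrating $\Delta F=3+2R$ over $\{f\le s\}$ gives $s\mathcal V'-3\mathcal V=2I+4I'/s$. Dividing by $s^4$ and integrating to infinity, we get $\mathcal V(s)=\frac43\pi Vs^3+O(s)$.

The second fundamental form of a level set is the restriction of $(g+2\mathrm{Ric})/|\nabla F|$. If $K$ is the Gauss curvature of the level set, the Gauss equation gives
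$$R=2K+2\,\mathrm{Ric}(n,n)-2f^{-2}+O(R/f^2).$$
Multiply by $|\nabla f|=1+O(R/f^2)$ and integrate, using the coarea formula and Gauss–Bonnet as in [X2]. The result is
$$I(r)=8\pi r-2\int_{s_0}^rs^{-2}\,d\mathcal V(s)+O(1)=8\pi(1-V)r+O(1).$$
Since $|f-d_o|\le C$ and $R\ge0$, the first claim follows. ∎

Let $M$ be as in Theorem 2, and let $r_i\to\infty$. Apply [ST] to $(ir_i)^{-2}g$ at $p$, and normalize with $\lambda=i$. This gives normalized flows $g_i(t)$ with $g_i(0)=r_i^{-2}g$ and $\kappa_i\to0$. They satisfy (2.1) on balls whose radii tend to infinity. We suppress $i$ in $\mu$, $m_t$ and $a$.

**Claim.** *For fixed $T\le T_0$ and $s\in[\frac12,2]$,*

$$\limsup_i\big|m_T(B_s)-8\pi(1-V)s\big|\le C\sqrt T,\qquad\limsup_i\int_{B_2}a\,dV_T\le C\sqrt T.\tag{6.1}$$

*Proof.* Every subsequence of the metrics $T^{-1}g_i(T)$, based at $p$, subconverges smoothly to a complete $(N,g_N,o)$ with $\mathrm{Ric}\ge0$ and $R\le C$. By (2.1), $N$ is at finite Gromov–Hausdorff distance from a tangent cone at infinity of $M$. By volume convergence, its asymptotic volume ratio is $V$. In view of Lemma 11 and scaling, it suffices to construct $F$ on $N$.

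View the same flows in the normalization $\lambda=\lambda_0$. The time $T$ becomes $\rho_i^2$, where $\rho_i=\lambda_0\sqrt T/i\to0$. The length $\rho_i$ corresponds to the length $r_i\sqrt T\to\infty$ in $(M,g)$. Thus $\theta_p\to1-V$ uniformly on $[\rho_i,\sqrt{\rho_i}]$. It follows that $E_i:=E(p,\rho_i)\to0$.

Take the function of Lemma 6 for $(p,\rho_i)$, and evolve it by the heat equation as in Proposition 7. Call the solution $F_i$. Apply Lemma 5 to $|F_i|$ and to $|g+2t\,\mathrm{Ric}-\nabla^2F_i|$. By (3.2) and (3.3), at time $t=\rho_i^2$ we have on $B_{50}$
$$|F_i|\le C\rho_i^2(1+d_p/\rho_i)^3,\qquad|g+2t\,\mathrm{Ric}-\nabla^2F_i|\le Ce^{d_p/\rho_i}E_i^{1/2}.$$
By interpolation, $|\nabla F_i|(p)\le C\rho_i$. So $\rho_i^{-2}F_i$ subconverges in $C^1_{\rm loc}$ to a weak, hence smooth, solution of $\nabla^2F=g_N+2\mathrm{Ric}$ with $|\nabla F|(o)\le C$. ∎

**Lower bound.** Lemma 5 applied to $\hat S$, together with Theorem 1, gives $m_t(B_2)\le C\mu(B_4)+C\le C$ for all $t\le T_0$.

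For small $\sigma$, let $\phi$ be a cutoff of $\varrho_p$, equal to $1$ where $\varrho_p\le1-\sigma$ and to $0$ where $\varrho_p\ge1$. By Lemma 4(2) and (2.4), $\frac d{dt}\int\hat S\phi\,dV_t\le C_\sigma t^{-1/2}$. For small $T$ this gives
$$\mu(B_1)\ge\int_{B_{1-2\sigma}}(S-a)\,dV_T-C_\sigma\sqrt T.$$
Use (6.1), and let $i\to\infty$, then $T\to0$, then $\sigma\to0$. Since $r_i$ was arbitrary, the lower limit is at least $8\pi(1-V)$.

**Upper bound.** Let $Q$ be the upper limit. By Theorem 1, $Q\le C$. If $V=1$, then $M$ is flat. So we may assume $0<\varepsilon:=4(1-V)\le\varepsilon_0$.

Choose $r_i$ realizing $Q$. Since $\theta_q(s)\le1-V+Cs^2$, the sets $Z_\rho$ are empty for small $\rho$, uniformly in $i$. Also $\limsup_i\mu(B_4)\le4Q$. For small $T$, (2.7), Proposition 9 and (6.1) give
$$Q\le e^{C_\sigma T}\big(8\pi(1-V)(1+2\sigma)+C(1-V)Q+C\sqrt T\big).$$
Letting $T\to0$ and then $\sigma\to0$, we get
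$$Q\le8\pi(1-V)+C(1-V)Q.$$
Inserting $Q\le C$ on the right gives $Q\le C(1-V)$. Inserting this improved bound proves Theorem 2. ∎

## 7. Proof of Theorem 3

We concentrate curvature near two radial segments, and then lengthen those segments without changing large-scale distances.

Choose $\beta\in(V,1)$ and $b\in(0,1/\beta)$ such that
$$Q_*:=8\pi(1-\beta)+4\pi b(1-\beta)^2>Q.$$

**Step 1: cross-sections.** Fix a smooth function $\mathcal A:[0,\infty)\to[\beta,1]$ with $\mathcal A(0)=\beta$, $\mathcal A=1$ on $[1,\infty)$, and $\mathcal A^2$ concave. On $S^2$ define
$$\gamma_\varepsilon=dx^2+A^2\sin^2x\,d\vartheta^2,\qquad A(x)=\mathcal A(-\varepsilon\log\sin x).$$
This metric is smooth, since it is round near the poles. Its area is $4\pi\beta_\varepsilon$, where $\beta\le\beta_\varepsilon\le1$ and $\beta_\varepsilon\to\beta$ as $\varepsilon\to0$.

Put $P_1=\varepsilon\mathcal A'\cot^2x\ge0$ and $P_2=-\varepsilon^2\mathcal A''\cot^2x\ge0$. Direct computation gives the Gauss curvature and Hessian
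$$K=1+\frac{P_1+P_2}A+O(\varepsilon),\qquad\nabla^2A=\operatorname{diag}\Big(P_1-P_2+O(\varepsilon),\ -P_1+\frac{A_x^2}A\Big).$$
We have $A_x^2\le C\varepsilon P_1$. Concavity of $\mathcal A^2$ gives $A_x^2/A\le P_2$. Therefore
$$\Delta A\le O(\varepsilon),\qquad\nabla^2A\le(P_1+O(\varepsilon))\gamma_\varepsilon.$$

Let $w_0=b(A-\beta)$ and $w=w_0(1-L\sin^2x)$. The constant $L$ will be fixed before $\varepsilon$, and error terms may depend on it. The quantities $w_0\sin x$, $A_x\sin x$ and $(P_1+P_2)\sin^2x$ are all $O(\varepsilon)$. Also $\nabla^2\sin^2x=2\gamma_\varepsilon+O(\sin^2x+\varepsilon)$. Hence

$$w=w_0+O(\varepsilon),\quad\nabla^2w=b\nabla^2A-2Lw_0\gamma_\varepsilon+O(\varepsilon),\quad|\nabla w|^2\le C\varepsilon(1+P_1).\tag{7.1}$$

**Step 2: a block.** Fix $j\ge2$. Let $\chi$ be a cutoff with compact support in $(\frac1{2j},2)$ and equal to $1$ on $[\frac1j,1]$. Consider
$$g=N^2dr^2+k(r)^2\gamma_\varepsilon,\qquad N=1+\chi(r)w,\qquad \tfrac1{2j}\le r\le2.$$
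Assume that, for some constants $c_1,\delta>0$,
$$c_1r\le k\le r/c_1,\qquad 0<k'\le1-c_1,\qquad -rk''\ge\delta.$$
We claim that $\mathrm{Ric}>0$ for a suitable $L$ and all sufficiently small $\varepsilon$. These choices depend on $k$ only through $c_1$ and $\delta$.

Let $n=N^{-1}\partial_r$ and $X=e/k$, where $e$ is a $\gamma_\varepsilon$-unit vector. With $\nabla$ and $\Delta$ taken on $(S^2,\gamma_\varepsilon)$, the Gauss, Codazzi and Riccati equations give
$$\begin{aligned}k^2\mathrm{Ric}(n,n)&=-\frac{\Delta N}N-\frac{2k}N\partial_r\Big(\frac{k'}N\Big),\\ k^2\mathrm{Ric}(X,X)&=K-\frac{k'^2}{N^2}-\frac{\nabla^2N(e,e)}N-\frac kN\partial_r\Big(\frac{k'}N\Big),\\ k^2|\mathrm{Ric}(n,X)|&=\frac{k'|dN(e)|}{N^2}.\end{aligned}$$
For small $\varepsilon$ we have $1-O(\varepsilon)\le N\le2+b$. Since $|\chi'|\le C_j\sqrt\chi$ and $0\le w_0\le b$, we can fix $L$ so large that
$$\Xi:=\frac{2L\chi w_0}N-\frac{kk''}{N^2}+\frac{kk'\chi'w_0}{N^3}\ge c_2>0$$
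whenever $\frac12\le N\le2+b$, with $c_2$ independent of $\varepsilon$. By (7.1),
$$k^2\mathrm{Ric}(n,n)\ge2\Xi-O(\varepsilon),$$
$$k^2\mathrm{Ric}(X,X)\ge1-\frac{k'^2}{N^2}+P_1\frac{N-\chi bA}{AN}+\Xi-O(\varepsilon)\ge c(1+P_1).$$
The last inequality uses $N-\chi bA=1-\chi b\beta+O(\varepsilon)$ and $b\beta<1$. The square of the mixed term is at most $C\varepsilon(1+P_1)$. This proves the claim.

For $r\in[\frac1j,1]$, the same formulas give
$$\int_{S^2}R\,Nk^2\,dV_{\gamma_\varepsilon}\ge2\int_{S^2}KN\,dV_{\gamma_\varepsilon}-2\int_{S^2}N^{-1}dV_{\gamma_\varepsilon}.$$
Here $\int K=4\pi$, and $\int N^{-1}\to4\pi\beta$ as $\varepsilon\to0$. The variation of $A$ concentrates at the poles, so
$$\int Kw\,dV_{\gamma_\varepsilon}\ge2\pi b\int_0^\pi(A-\beta)|A_x\cos x|\,dx-O(\varepsilon)\longrightarrow2\pi b(1-\beta)^2.$$
Therefore, as $\varepsilon\to0$,

$$\int_{\{1/j\le r\le1\}}R\,dV_g\ge(1-1/j)\,(Q_*-o(1)).\tag{7.2}$$

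**Step 3: joining the blocks.** We change the cross-section slowly, as in Colding–Naber [CN]. Fix $V<V'<V''<\beta$. For small $\varepsilon$, the metric $\bar\gamma_\varepsilon=\gamma_\varepsilon/\beta_\varepsilon$ has area $4\pi$ and curvature greater than $V''$.

Varying $\varepsilon$ joins any two of these metrics through metrics with the same two properties. Replacing $\mathcal A^2$ by $1-s+s\mathcal A^2$, for $0\le s\le1$, joins them in the same way to the round metric. By Moser's theorem, we may pull back along these paths so that the area form is constant.

Consider metrics $dr^2+H(r)^2\bar\gamma(r)$ on $\mathbb R^3$, where $\bar\gamma(r)$ is round for $r\le1$. We take $H$ smooth and concave, equal to $r$ near $0$, and with
$$H'(r)=\sqrt V+\int_{\log r}^\infty m\qquad(r\ge1).$$
Here $m>0$ is a smooth function, to be chosen with $\int_0^\infty m\le\sqrt{V'}-\sqrt V$. Divide $[1,\infty)$ alternately into transition intervals and blocks $[r_j/2j,2r_j]$, for $j\ge2$. We make the choices in the following order.

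First choose $\delta_j>0$ with $\sum\delta_j\log(4j)$ small, and require $m\ge\delta_j$ on the $j$th block. After scaling by $r_j$, the function $k=H/\sqrt{\beta_\varepsilon}$ satisfies the hypotheses of Step 2, uniformly in the remaining choices.

Next choose $\varepsilon_j$ so small that Step 2 applies and the error in (7.2) is at most $1/j$. Require also that $N\ge1-1/j$ everywhere, and that $N\le1+1/j$ outside polar caps of radius $j^{-3}$. On the $j$th block use the cross-section $\bar\gamma_{\varepsilon_j}$, and insert the factor $N^2$ of Step 2. Since $N=1$ near the ends of the block, the metric remains smooth.

Finally, traverse the path leading to $\bar\gamma_{\varepsilon_j}$ over an interval of length $T_j$ in $\log r$, keeping it stationary near the ends. Because the area form is constant, on this interval we have, for unit $X\perp\partial_r$,
$$r^2\mathrm{Ric}(\partial_r,\partial_r)\ge2m-\frac{C_j}{T_j^2},\quad r^2|\mathrm{Ric}(\partial_r,X)|\le\frac{C_j}{T_j},\quad r^2\mathrm{Ric}(X,X)\ge V''-V'-\frac{C_j}{T_j}.$$
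The constant $C_j$ does not depend on $T_j$ or $m$. Thus $\mathrm{Ric}\ge0$ there if $T_j$ is large and $m\ge C_j'/T_j^2$. Choose $T_j\to\infty$ with $\sum C_j'/T_j$ small. Then a smooth $m$ exists that meets all the lower bounds and the integral bound.

The resulting metric has $\mathrm{Ric}\ge0$. A radial path can avoid the polar caps in the $j$th block at a cost of $O(j^{-2})$ times the inner radius of that block. Hence the distance from the origin is $(1+o(1))r$, and the metric is complete. Since $N$ is bounded and tends to $1$ off the shrinking caps, the asymptotic volume ratio is $V$. By (7.2), the upper limit is at least $Q_*>Q$.

On a transition interval, $R\le2(K_{\bar\gamma}-H'^2)/H^2-4H''/H$. So the integral of $R$ over a slice is at most $8\pi(1-V)+16\pi m$. Now evaluate the normalized integral at the outer ends of the transition intervals. The region preceding the interval is negligible, by Theorem 1 and $T_j\to\infty$. The term involving $m$ is negligible because $m$ is integrable. So the lower limit is at most $8\pi(1-V)$, and equality holds by Theorem 2. ∎

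## References

[BCW] R. Bamler, E. Cabezas-Rivas, B. Wilking, *The Ricci flow under almost non-negative curvature conditions*, Invent. Math. 217 (2019).

[C] T. Colding, *Ricci curvature and volume convergence*, Ann. of Math. 145 (1997).

[CC1] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).

[CC2] J. Cheeger, T. Colding, *On the structure of spaces with Ricci curvature bounded below. I*, J. Differential Geom. 46 (1997).

[CJN] J. Cheeger, W. Jiang, A. Naber, *Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below*, Ann. of Math. 193 (2021); arXiv:1805.07988.

[CM] A. Cucinotta, A. Mondino, *On manifolds with almost non-negative Ricci curvature and integrally-positive $k^{th}$-scalar curvature* (2026).

[CN] T. Colding, A. Naber, *Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications*, Geom. Funct. Anal. 23 (2013).

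[CXZ] Z. Chen, G. Xu, S. Zhang, *Integrals and rigidity on manifolds with nonnegative Ricci curvature*, arXiv:2602.10393.

[D] J. Deng, *Cohn–Vossen-type inequalities for three-manifolds and locally conformally flat manifolds*, arXiv:2606.01368.

[DSS] A. Deruelle, F. Schulze, M. Simon, *On the Hamilton–Lott conjecture in higher dimensions*, preprint (2024).

[H1] Q. Hu, *Scalar curvature growth on nonnegatively curved three-manifolds*, arXiv:2609.26717.

[H2] Q. Hu, *Scalar curvature integrals on geodesic balls*, arXiv:2610.29596.

[HZ] T. Hao, J. Zhu, *A counterexample to Yau's conjectured asymptotic scalar-curvature integral bound*, arXiv:2609.06533.

[JL] W. Jiang, G. Liu, *An $L^1$ bound for Ricci curvature on Kähler manifolds*, arXiv:2610.28142.

[JN] W. Jiang, A. Naber, *$L^2$ curvature bounds on manifolds with bounded Ricci curvature*, Ann. of Math. 193 (2021).

[M] S. Ma, *Cohn-Vossen theory for locally conformally flat manifolds*, arXiv:2606.13979.

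[MW] O. Munteanu, J. Wang, *Sharp integral bound of scalar curvature on 3-manifolds*, Trans. Amer. Math. Soc., to appear.

[N] A. Naber, *Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds*, SIGMA 16 (2020).

[P] A. Petrunin, *An upper bound for the curvature integral*, St. Petersburg Math. J. 20 (2009).

[ST] M. Simon, P. Topping, *Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces*, Geom. Topol. 25 (2021); arXiv:1706.09490.

[X1] G. Xu, *Integral of scalar curvature on non-parabolic manifolds*, J. Geom. Anal. 30 (2020).

[X2] G. Xu, *Integral of scalar curvature on manifolds with a pole*, Proc. Amer. Math. Soc. 152 (2024).

[X3] G. Xu, *Integral of scalar curvature under volume collapse*, arXiv:2609.10160.

[X4] G. Xu, *Integral of scalar curvature: sharp asymptotic bounds and rigidity*, arXiv:2609.26357.

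[Y] S.-T. Yau, *Open problems in geometry*, in *Chern: A Great Geometer of the Twentieth Century*, International Press, 1992.
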